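\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{{\sf x}}
\newcommand{\y}{{\sf y}}
\newcommand{\z}{{\sf z}}
\newcommand{\NP}{{\sf NP}}
\newcommand{\PSPACE}{{\sf PSPACE}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lemma}[Thm]{Lemma}
\newtheorem{defn}[Thm]{Definition}
\newtheorem*{univ-thm}{Universality Theorem}
\newtheorem*{real-thm}{Realization Theorem}
\newtheorem*{length-thm}{Length Theorem}
\theoremstyle{definition}
\newtheorem{remark}[Thm]{Remark}
\newtheorem{example}[Thm]{Example}

\begin{document}

\title{Universality of growth functions in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pansu's theorem gives the leading term of the growth function of a nilpotent group. We ask what the remaining terms can contain, and answer this up to a polynomial change of radius. There is one nilpotent group of class three in which the half-differences of growth functions, for varying generating sets, are exactly the polynomially bounded functions computable in nondeterministic linear space. No group of polynomial growth yields any others.

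For a large class of functions the radius need not be changed. For example, a nilpotent group of class three has two word metrics, differing by at most $1$, whose balls of radius $n$ differ in size by exactly twice the number of primes up to $n$, for every $n\ge5$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the exact number $\beta_S(n)$ of elements of length at most $n$ in a nilpotent group, and the way this number depends on the generating set $S$. By Pansu's theorem \cite{pansu}, $\beta_S(n)\sim Vn^d$, where $V$ is the volume of a limit shape. For the Heisenberg group, Duchin and Mooney \cite{DM} described all the limit shapes and used them to study properties of word metrics that the asymptotic cone forgets. Duchin and Shapiro \cite{DS} went on to prove that every growth function of that group is eventually a quasipolynomial.

For a general nilpotent group one would like to know what replaces the quasipolynomials. There is an evident restriction. The coordinates of an element of length $n$ have $O(\log n)$ digits, so a ball can be counted with little memory. We show that for differences of growth functions, and up to a polynomial change of radius, there is no other restriction.

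Our method is to compare generating sets whose balls agree except at a few extreme points. In Section~\ref{holes} this gives access to the sizes $|P^n|$ of arbitrary product sets. In Section~\ref{filters} we use signed sums of product sets to prescribe the order of the letters in a word and to impose equations of class two. In Section~\ref{programs} we make the remaining words run a program, with a sum of squares in the third layer recording any illegal step.

The two main results are assembled in Section~\ref{universal}. Let $U$ be the group of $4\times4$ upper unitriangular integer matrices, and put
$$\Gamma_m=U^m\times\Z^{4m}.$$
This group is torsion-free and nilpotent of class three. The first result is Theorem~\ref{univ}.

\begin{univ-thm}
There is an $m$ with the following property. A function $F:\{2,3,\dots\}\to\Z$ is polynomially bounded and computable in nondeterministic linear space if and only if there are generating sets $S,T$ of $\Gamma_m$ and an integer $\kappa\ge1$ with
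$$\beta_S(n^\kappa)-\beta_T(n^\kappa)=2F(n)\qquad\text{for all }n\ge2.$$
No further functions arise in any group of polynomial growth.
\end{univ-thm}

The factor $2$ is forced, since balls in a torsion-free group have odd size. The full theorem also recovers $F$ from a single growth function, as a residue. The second result, Theorem~\ref{real}, says when the change of radius can be avoided.

\begin{real-thm}
Suppose that $F(n)$ counts the tuples in $\{0,\dots,n\}^k$ with a property that can be verified in space $O(\log n)$ and time $O(n^\alpha)$, where $\alpha<1$. Then some $\Gamma_m$ has generating sets $S,T$, whose word metrics differ by at most $1$, such that
$$\beta_S(n)-\beta_T(n)=2F(n)\qquad\text{for all }n\ge5.$$
Conversely, every growth function of a group of polynomial growth is such a count for every $\alpha>1$.
\end{real-thm}

In particular the two metrics have the same limit shape. The theorems concern lower-order terms, and we do not determine which constants $V$ occur.

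In Section~\ref{length} we explain why class three is the natural threshold (Theorem~\ref{lengththm}).

\begin{length-thm}
With the input in binary, deciding whether $|g|_S\le n$ is in $\NP$ for every nilpotent group of class two. It is $\PSPACE$-complete for some group of class three.
\end{length-thm}

It follows that groups of class two cannot be universal unless $\PSPACE$ is contained in the counting hierarchy.

\subsection{The Heisenberg and Engel groups}
Let $H$ be the integer Heisenberg group of $3\times3$ upper unitriangular matrices, with standard generators $\x,\y$ and central element $\z=\x\y\x^{-1}\y^{-1}$. The elements $\x^i\y\x^j$, for $(i,j)\in\Z^2$, are pairwise distinct.

The \emph{Engel group} $E$ will be the group of pairs $(q,v)$, where $q\in\Z[\xi]$ has degree at most $2$ and $v\in\Z$, with product
$$(q,v)(q',v')=\bigl(q(\xi)+q'(\xi+v),\ v+v'\bigr).$$
It acts faithfully by affine maps on the polynomials of degree at most $2$. In the basis $1,\xi,\xi^2$ this action embeds $E$ in $U$. The constant polynomials form a central subgroup $\Z$, and in the same way $E/\Z$ embeds in $H$. We also regard $\Z$ as a subgroup of $H$, and $H$ as a subgroup of $U$.

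\subsection{Growth functions, product sets, and machines}
Generating sets are finite and symmetric. We take them to contain the identity, which does not affect the metric, so that $\beta_S(n)=|S^n|$. For an arbitrary finite set $P$, we write $P^n$ for the set of products of exactly $n$ elements of $P$. In additive notation this is $nP$. Intervals $[a,b]$ are intervals of integers.

\begin{defn}
A function of $n\ge1$ is an \emph{$m$-combination} if it is a sum of at most $m$ terms $\pm|P^n|$, where each $P$ is a nonempty finite subset of $U^m$.
\end{defn}

An $m$-combination is an $m'$-combination for all $m'\ge m$, and the sum or difference of two $m$-combinations is a $2m$-combination.

A \emph{machine} is a nondeterministic one-tape Turing machine, with integers written in binary. A set is \emph{accepted} within given bounds on space and time if some machine accepts exactly its members, each by at least one computation obeying the bounds. A function is \emph{computable in nondeterministic linear space} if its graph is accepted in space linear in the length of the input. For a polynomially bounded function of $n$, this means space $O(\log n)$. By Kuroda's theorem \cite{kuroda}, it is the same as asking that the graph be a context-sensitive language.

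\begin{defn}
Let $\alpha>0$. A function $F$ is a \emph{count of exponent $\alpha$} if there are an integer $k$ and a set $X$ of pairs $(n,y)$ with $y\in[0,n]^k$, accepted in space $O(\log n)$ and time $O(n^\alpha)$, such that $F(n)=\#\{y:(n,y)\in X\}$ for all $n\ge5$.
\end{defn}

The upper bounds use four classical results. A finitely generated group of polynomial growth has a torsion-free nilpotent subgroup of finite index (Gromov \cite{gromov}). A finitely generated torsion-free nilpotent group embeds in a group of unitriangular integer matrices (Jennings \cite{jennings}). Nondeterministic linear space is closed under complement (Immerman \cite{immerman}, Szelepcs\'enyi \cite{szel}), and it is contained in $\PSPACE$ (Savitch \cite{savitch}).

\subsection{Relationship to earlier work}
Benson \cite{benson} proved that virtually abelian groups have rational growth series for all generating sets. Shapiro \cite{shapiro} computed the growth of $H$ in the standard generators, and \cite{DS} established rationality for all generators. Stoll \cite{stoll1} showed that a higher Heisenberg group has both rational and transcendental growth series, the obstruction to rationality being the constant $V$. Upper bounds for the error in Pansu's theorem are due to Stoll \cite{stoll2} in class two and to Breuillard and Le Donne \cite{BLD} in general. For product sets in abelian groups, $|nP|$ is eventually a polynomial by Khovanskii's theorem \cite{khov}. We know of no earlier description of the span of the growth functions of nilpotent groups.

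The model for our statements is the theorem of Sapir, Birget and Rips \cite{SBR}, which describes large Dehn functions in terms of nondeterministic time. Anick \cite{anick} encoded Diophantine equations in the Hilbert series of algebras. The closest work is on cogrowth, where one counts words instead of elements. Garrabrant and Pak \cite{GP} encoded computations in the parity of the cogrowth of linear groups, and Pak and Soukup \cite{PS} encoded Diophantine equations in congruences for the cogrowth of unitriangular groups. Counting elements needs other devices, because unwanted words can reach the same element as wanted ones.

Several ingredients have precedents. Powers of $H$ were used to express polynomial equations by K\"onig, Lohrey and Zetzsche \cite{KLZ}. Bodart \cite{bodart} used the top coordinate of the Engel group to constrain geodesics. The simulation of stacks by counters goes back to Minsky \cite{minsky}. The idea of checking many zero tests through one nonnegative quantity appears in the work of Czerwi\'nski and Orlikowski \cite{CO} on vector addition systems. Lemma~\ref{blocks} adapts a pigeonhole argument of Eisenbrand and Shmonin \cite{ES}.

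\section{From product sets to balls}\label{holes}

\subsection{Cubes with a hole}
Let $Q=[-2,2]^c\subset\Z^c$. For a vertex $v$ of $Q$ and $n\ge1$, set
$$Q_v(n)=nQ\setminus\{nv-\sgn(v_1)e_1\},\qquad Q_v=Q_v(1).$$
Thus we remove one point next to a vertex. Note that $-Q_v=Q_{-v}$.

\begin{lemma}[Persistence of holes]\label{hole}
Let each of $D_1,\dots,D_n$ be either $Q$ or one of the sets $Q_v$. If they all equal the same $Q_v$, then their sum is $Q_v(n)$. Otherwise their sum is $nQ$.
\end{lemma}

\begin{proof}
By induction it suffices to compute $A+B$, where $A$ is $aQ$ or some $Q_v(a)$, and $B$ is $bQ$ or some $Q_{v'}(b)$. Consider the representations of a point $p\in(a+b)Q$ as a sum from $aQ\times bQ$. Passing to $A\times B$ destroys at most two of them.

A coordinate of $p$ can be split in one way if it is extreme, in two ways if it is next to an extreme value, and in at least three ways otherwise. So there are two cases to examine. If $p$ is a vertex, it is a sum of vertices, and these have not been removed. If $p=(a+b)u-e$ is next to the vertex $(a+b)u$, its representations are $(au-e)+bu$ and $au+(bu-e)$. Both are destroyed exactly when $A=Q_u(a)$, $B=Q_u(b)$ and $e=\sgn(u_1)e_1$.
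\end{proof}

\subsection{Isolating a face}
A hole survives only along words that never leave one family of letters. We attach holes to families that span different faces of the limit polytope.

\begin{lemma}[Face formula]\label{face}
Let $P_1,\dots,P_m$ be nonempty finite subsets of a finitely generated group $N$. The group $N\times\Z^m\times\Z^{2m}$ has generating sets $S_I$, indexed by $I\subset[1,m]$, such that
$$\beta_{S_I}(n)=(4n+1)^{2m}\beta_0(n)-2\sum_{i\in I}|P_i^n|\qquad(n\ge1),$$
where $\beta_0$ is integer-valued and independent of $I$. Any two of the corresponding word metrics differ by at most $1$.
\end{lemma}

\begin{proof}
Choose a generating set $W$ of $N$. Let $S_0\subset N\times\Z^m$ be the union of the disjoint families
$$W\times\{0\},\qquad P_i\times\{e_i\},\qquad P_i^{-1}\times\{-e_i\}\qquad(1\le i\le m),$$
and let $\beta_0(n)=|S_0^n|$. Take $c=2m$, and choose distinct vertices $u_1,\dots,u_m$ of $Q$ with first coordinate $2$. Define $S_I=\bigcup_{s\in S_0}\{s\}\times D(s)$ as follows. For $i\in I$, put $D(s)=Q_{u_i}$ on $P_i\times\{e_i\}$ and $D(s)=Q_{-u_i}$ on the inverse family. For every other $s$, put $D(s)=Q$. The set $S_I$ is symmetric. It generates, since it projects onto $S_0$ and contains $\{1\}\times Q$.

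The fiber of $S_I^n$ over $g\in S_0^n$ is the union of the sets $D(s_1)+\dots+D(s_n)$ over all spellings $g=s_1\cdots s_n$. A spelling lies entirely in the family $(P_i\times\{e_i\})^{\pm1}$ if and only if the $\Z^m$-coordinate of $g$ is $\pm ne_i$. This is a condition on $g$ alone, and for each sign it holds for $|P_i^n|$ elements. By Lemma~\ref{hole}, the fiber is $nQ$ minus one point if this condition holds for some $i\in I$, and it is $nQ$ otherwise. This gives the formula.

Finally, Lemma~\ref{hole} shows that for any $I$ and $I'$,
$$S_I^n\subset S_0^n\times(n+1)Q=S_{I'}^n\cdot(\{1\}\times Q)\subset S_{I'}^{n+1}.\qedhere$$
\end{proof}

\begin{prop}[Combinations and growth]\label{balls}
If $f$ is an $m$-combination, then $\Gamma_m$ has generating sets $S,T,S'$ such that, for all $n\ge1$,
$$\beta_S(n)-\beta_T(n)=2f(n),\qquad \beta_{S'}(n)\equiv2f(n)\pmod{(4n+1)^m}.$$
The word metrics of $S$ and $T$ differ by at most $1$.
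\end{prop}

\begin{proof}
Write $f(n)=\sum_{i=1}^mc_i|P_i^n|$ with $c_i\in\{0,\pm1\}$. We apply Lemma~\ref{face} twice with $N=U^m\times\Z^m$.

First use the sets $P_i\times\{0\}$. Let $S$ correspond to $I=\{i:c_i=-1\}$ and $T$ to $I=\{i:c_i=1\}$.

Next replace $P_i\times\{0\}$, for each $i$ with $c_i=1$, by $P_i\times Q_v$, where $Q_v$ is a cube with a hole in $\Z^m$. The $n$th power of this set has size $((4n+1)^m-1)|P_i^n|$. Hence, whenever $c_i\ne0$, the $n$th power of the $i$th set has size congruent to $-c_i|P_i^n|$. Let $S'$ correspond to $I=\{i:c_i\ne0\}$.
\end{proof}

\section{Filtering words}\label{filters}

\subsection{Prescribing the order of letters}
We need two counts in $\Z$. For $\ell\ge1$ the set $\ell\{0,1,3\}$ is $[0,3\ell]\setminus\{3\ell-1\}$. For $\ell\ge2$ the set $\ell\{0,1,4\}$ is $[0,4\ell]\setminus\{4\ell-1,4\ell-2,4\ell-5\}$. Checking $\ell=0,1$ separately, we obtain
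\begin{equation}\label{once}
|\ell\{0,1,4\}|-3|\ell\{0,1,3\}|+5|\ell\{0,1\}|-3|\ell\{0\}|=\mathbf 1_{\ell=1}\qquad(\ell\ge0).
\end{equation}
Also, for $i\ge0$,
\begin{equation}\label{none}
\begin{split}
\bigl|[0,i]+\{0,1\}\bigr|-\bigl|[0,i]+\{0\}\bigr|&=1,\\
\bigl|[0,i]+\{0,1,2\}\bigr|-\bigl|[0,i]+\{0,2\}\bigr|&=\mathbf 1_{i=0}.
\end{split}
\end{equation}

Call a word $\tau$ in the alphabet $\{1,\dots,5\}$ \emph{ordered} if it has the form $1\,2^a\,3\,4^b\,5$ with $a,b\ge0$. This means that each of $1,3,5$ occurs exactly once, and that the following four conditions hold.
$$\begin{array}{c|c|l}
\text{marker}&\text{watched letters}&\text{condition}\\ \hline
1&2,3,4,5&\text{no watched letter precedes the marker}\\
5&1,2,3,4&\text{no watched letter follows the marker}\\
3&4&\text{no watched letter precedes the marker}\\
3&2&\text{no watched letter follows the marker}
\end{array}$$
Each row defines a homomorphism from words to $H$, sending the marker to $\y$, the watched letters to $\x$, and the others to the identity. Together these give a homomorphism $\lambda$ to $H^4$.

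The value $\lambda(\tau)$ determines how often each marker occurs. If the marker of a row occurs once, with $i$ watched letters before it and $j$ after it, then the corresponding component of $\lambda(\tau)$ is $\x^i\y\x^j$, which determines $i$ and $j$. In particular, \emph{an ordered word shares its value under $\lambda$ with no other word}.

\begin{lemma}[Order filter]\label{order}
For nonempty finite sets $R_1,\dots,R_5\subset U^m$, the function
$$n\mapsto\sum_{a+b=n-3}|R_1R_2^aR_3R_4^bR_5|$$
is an $m'$-combination, where $m'$ depends only on $m$.
\end{lemma}

\begin{proof}
A \emph{decoration} $D$ assigns to each letter $t$ a nonempty finite subset $D(t)$ of a group. For a word $\tau=t_1\cdots t_n$, write $D(\tau)=D(t_1)\cdots D(t_n)$ and $R(\tau)=R_{t_1}\cdots R_{t_n}$. We use seven decorations.

The decorations $D_1,D_2,D_3$ take values in $\Z$ and belong to the markers $1,3,5$. Each assigns to its marker one of the four sets $A$ appearing in \eqref{once}, and assigns $\{0\}$ to the other letters. Its value on $\tau$ is $\ell A$, where $\ell$ is the number of occurrences of the marker.

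The decorations $D_4,\dots,D_7$ take values in $H$ and belong to the four rows. Each assigns $\{1,\x\}$ to the watched letters, the set $\{\x^s\y\x^{s'}:s\in B,\ s'\in B'\}$ to the marker, and $\{1\}$ to the other letters. Here $B$ and $B'$ are chosen among the four sets appearing in \eqref{none}. If the marker occurs once, with $i$ watched letters before it and $j$ after it, then the value on $\tau$ depends only on $(i,j)$ and has size
$$\bigl|[0,i]+B\bigr|\cdot\bigl|[0,j]+B'\bigr|.$$

For each choice of the seven decorations, let
$$P=\bigcup_{t=1}^5R_t\times\{\lambda(t)\}\times D_1(t)\times\dots\times D_7(t)\subset U^{m+11}.$$
Then
$$|P^n|=\sum_{h\in H^4}\ \Bigl|\bigcup_{|\tau|=n,\ \lambda(\tau)=h}R(\tau)\times D_1(\tau)\times\dots\times D_7(\tau)\Bigr|.$$
For fixed $h$, the sets $D_1(\tau),D_2(\tau),D_3(\tau)$ do not depend on $\tau$, so their sizes factor out of the summand. Combine the choices of $D_1,D_2,D_3$ with the coefficients in \eqref{once}. This removes these three factors and leaves only those $h$ for which every marker occurs once.

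For such $h$, the sets $D_4(\tau),\dots,D_7(\tau)$ do not depend on $\tau$ either. By \eqref{none}, a signed sum over four choices of $(B,B')$ replaces the size of one of them by $\mathbf 1_{i=0}$ or by $\mathbf 1_{j=0}$, as its row requires. After doing this in all four rows, we are left with the sum of $|R(\tau)|$ over the ordered words of length $n$. We have used $12^3\cdot4^4$ terms $\pm|P^n|$.
\end{proof}

\subsection{Counting in a kernel}
Now that we control the first and last letters, we can conjugate a whole word. A set and its conjugate will overlap exactly along a prescribed kernel.

\begin{lemma}[Kernel filter]\label{kernel}
Let $N\le U^m$, let $\psi:N\to H^p$ be a homomorphism with $p\ge1$, and let $R_1,\dots,R_4\subset N$ be nonempty and finite. Then
$$n\mapsto\sum_{a+b=n-3}\bigl|R_1R_2^aR_3R_4^b\cap\ker\psi\bigr|$$
is an $m'$-combination, where $m'$ depends only on $m$ and $p$.
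\end{lemma}

\begin{proof}
Define $\theta:H\to U^2$ by the block matrices $\theta(h)=(h\oplus1,\ 1\oplus h)$. Let $\sigma_0=(I+e_{34},\ I+e_{12})$, where the $e_{ij}$ are matrix units. The first components of $\theta(h)$ and $\sigma_0$ commute exactly when $h_{13}=h_{23}=0$. The second components commute exactly when $h_{12}=h_{13}=0$. So $\theta(h)$ commutes with $\sigma_0$ only for $h=1$.

Identify $N$ with its image in $U^m\times(U^2)^p$ under $g\mapsto(g,\theta\psi(g))$, applying $\theta$ in each coordinate. Put $\sigma=(1,\sigma_0,\dots,\sigma_0)$. Conjugation by $\sigma$ does not change the $U^m$-coordinate, which determines an element of $N$. Therefore, for any finite $A\subset N$,
$$A\cap\sigma A\sigma^{-1}=A\cap\ker\psi.$$
The $(3,4)$ entry of the first new copy of $U$ is a homomorphism to $\Z$ that vanishes on $N$ and equals $1$ on $\sigma$. Hence the sets $\sigma A$, $A\sigma^{-1}$ and $A\cup\sigma A\sigma^{-1}$ are disjoint, and
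$$|A\cap\ker\psi|=4|A|-\bigl|\{1,\sigma\}A\{1,\sigma^{-1}\}\bigr|.$$
Take $A=R_1R_2^aR_3R_4^b$ and sum over $a+b=n-3$. Lemma~\ref{order} applies to the first term with $R_5=\{1\}$. It applies to the second with $R_1$ replaced by $\{1,\sigma\}R_1$ and with $R_5=\{1,\sigma^{-1}\}$.
\end{proof}

\section{Programs in the Engel group}\label{programs}

\subsection{Programs}
An \emph{instruction} of type $(r,k)$ is a tuple $(J,u,v,t,y)$ with $J\subset[1,r]$, $u,v\in\Z^r$, $t\in\Z$ and $y\in\Z^k$. It acts on $r$ integer registers. It checks that register $j$ contains $u_j$ for each $j\in J$, adds $v$ to the registers, and adds $(t,y)$ to the output. A \emph{program} is a finite set of instructions.

Let $\rho$ be a sequence of instructions $(J_i,u_i,v_i,t_i,y_i)$, $1\le i\le l$, from a program. Put $x_i=v_1+\dots+v_i$, with $x_0=0$. We call $\rho$ \emph{legal} if $x_{i-1}$ and $u_i$ agree on $J_i$ for every $i$, and \emph{accepting} if in addition $x_l=e_1$. Its \emph{output} is $(t(\rho),y(\rho))=\sum_i(t_i,y_i)$.

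\begin{defn}
A program \emph{lists} a set $X\subset\Z\times\Z^k$ if there is an integer $C\ge1$ such that, for $n\ge5$, every output $(n,y)$ of an accepting sequence lies in $X$, and every $(n,y)\in X$ is the output of an accepting sequence of length at most $Cn$.
\end{defn}

\begin{lemma}[Simulation of machines]\label{simulate}\
\begin{enumerate}
\item Let $0<\alpha<1$. A set $X$ of pairs $(n,y)$ with $y\in[0,n]^k$ that is accepted in space $O(\log n)$ and time $O(n^\alpha)$ is listed by a program.
\item There is an absolute constant $r_0$ with the following property. If $F$ is polynomially bounded and computable in nondeterministic linear space, then for every sufficiently large $\kappa$ the set
$$\{(n^\kappa,y):n\ge2,\ 1\le y\le F(n)\}$$
is listed by a program of type $(r_0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the first register hold a line number, checked by every instruction, with initial line $0$ and final line $1$. A program can then carry out any nondeterministic flowchart whose steps add constants to the registers and the output, or check that a register is zero.

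The basic routine \emph{drains} a register. It repeatedly subtracts a fixed $p>0$ from that register while adding fixed amounts elsewhere, stops at any time, and checks that the register is zero. This can be done legally exactly when the content is a nonnegative multiple of $p$, and the result is then unique. With one spare register we can thus replace a content $x\ge0$ by $2x+b$ in $O(x+1)$ steps, for fixed $b\ge0$. We can likewise replace it by $(x-b)/2$, and this is legal exactly when the result is a nonnegative integer.

These operations, with $b\in\{1,2\}$, push and pop the letter $b$ on a stack over a two-letter alphabet. The empty stack is $0$. An operation on a stack of height $h$ costs $O(2^h)$ steps. Two stacks simulate the tape of a machine, with heights proportional to its space and with $O(1)$ stack operations per move.

(1) We first make the stack operations cheaper. Divide each stack into $s$ consecutive pieces, each held in its own register, and let the line number record the active piece. A push may first advance to the next piece. To return to the previous piece, the program must check that the active one is empty. All legal choices simulate the same stack. Along a computation in space $O(\log n)$, suitable choices keep every piece at height at most $(1-\alpha)\log_2n+1$, provided the constant $s$ is large enough. Each stack operation then costs $O(n^{1-\alpha})$ steps.

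The program guesses the binary digits of $n,y_1,\dots,y_k$, starting each number at its leading digit. It writes each digit $b$ on the simulated tape and also applies $x\mapsto2x+b$ to an auxiliary register. At the end of each number it drains that register into the corresponding output coordinate. The work on the auxiliary register is bounded by a geometric series with sum $O(n)$. The program then simulates the machine. If the machine accepts, the program empties the stacks and moves to the final line. Only members of $X$ are output, and each is output within $O(n)+O(n^\alpha+\log n)\cdot O(n^{1-\alpha})=O(n)$ steps.

(2) A machine accepts $\{(n,y):n\ge2,\ 1\le y\le F(n)\}$ in space $O(\log n)$ by guessing and verifying $F(n)$. Removing repeated configurations makes an accepting computation polynomially long in $n$. Proceed as in (1) with two undivided stacks, but keep $n$ in a register instead of sending it to the output. For an accepted pair, all this takes $O(n^c)$ steps, where $c$ depends only on $F$ and the machine.

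Let $\kappa\ge c$. Before finishing, the program computes $n^\kappa$ by $\kappa$ multiplications. To multiply $x$ by $n$, it repeatedly subtracts $1$ from $x$ and adds $n$ to a second register, and finally checks that $x=0$. To add $n$, it drains the register holding $n$ into both the second register and a spare, and then drains the spare back. One multiplication costs $O(xn)$ steps, so together they cost $O(n^\kappa)$. The program drains $n^\kappa$ into the output and empties the other working registers. The number of registers depends on neither $F$ nor $\kappa$.
\end{proof}

\subsection{Counting outputs}
Fix a program of type $(r,k)$. To an instruction $(J,u,v,t,y)$ and a sign $\epsilon=\pm1$ we associate an element of $E^r$. Its $j$th component is $(\epsilon(\xi-u_j)^2,v_j)$ if $j\in J$, and $(0,v_j)$ otherwise. For any sequence $\rho$ of length $l$, legal or not, let $g_\rho^\epsilon$ be the product of these elements. Its $j$th component is $(\epsilon q_{\rho,j},x_{l,j})$, where
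\begin{equation}\label{penalty}
q_{\rho,j}(\xi)=\sum_{i:\ j\in J_i}(\xi+x_{i-1,j}-u_{i,j})^2.
\end{equation}
The \emph{penalty} $w(\rho)=(q_{\rho,j}(0))_j$ has nonnegative entries, and it vanishes exactly when $\rho$ is legal.

The penalty lies in the third layer, so Lemma~\ref{kernel} cannot force it to vanish. We use its sign instead. A set of nonnegative vectors meets its negative at most in zero.

\begin{Thm}[Counting outputs]\label{count}
If a program of type $(r,k)$ lists $X$, then the function $\#\{y:(n,y)\in X\}$ agrees for $n\ge5$ with an $m$-combination, where $m$ depends only on $r$ and $k$.
\end{Thm}

\begin{proof}
Let $N=E^r\times H\times\Z^2\times\Z^k$. Let $Z\cong\Z^r\times\Z^k$ be the central subgroup formed by the constant polynomials and the last factor. The group $N$ embeds in $U^{r+k+3}$, and $N/Z$ embeds in $H^{r+3}$.

Put $K=6C$, where $C$ is the constant in the definition of listing. Let $h\in E^r$ have zero polynomials and translation vector $-e_1$. For a nonempty set of signs $\Sigma\subset\{\pm1\}$, define
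\begin{align*}
R_1&=\bigl\{(1,\ \x^\epsilon,\ (-3,0),\ 0):\epsilon\in\Sigma\bigr\},\\
R_2&=\bigl\{(g^\epsilon_\rho,\ \y^\epsilon\z^{-1},\ (t(\rho)-1,1),\ y(\rho)):\epsilon\in\Sigma,\ 0\le|\rho|\le K\bigr\},\\
R_3&=\bigl\{(h,\ \x^{\epsilon'},\ (0,-\delta),\ 0):\epsilon'=\pm1,\ \delta\in\{0,1\}\bigr\},\\
R_4&=\bigl\{((c_j\xi^2,0)_j,\ \y^i,\ (-1,-1),\ 0):c_j\in[-K,K],\ i\in[-2,2]\bigr\}.
\end{align*}
Fix $n\ge5$. Consider a word in $R_1R_2^aR_3R_4^b$, with $a+b=n-3$, whose value lies in $Z$. Let $\rho$ be the concatenation of its $a$ sequences of instructions. We read the factors of $N$ in turn.

The factor $\Z^2$ gives $t(\rho)=n$ and $a-b=\delta\in\{0,1\}$. Thus $a$ and $b$ are determined by $n$, with
$$b=\lfloor(n-3)/2\rfloor\ge n/6,\qquad b\le a\le2b.$$

Let $\epsilon$ be the sign of the first letter, and let $s$ be the sum of the signs of the letters from $R_2$. The component in $H$ has the form $\x^\epsilon\y^s\x^{\epsilon'}\y^{s'}\z^{-a}$. It is trivial exactly when $\epsilon'=-\epsilon$, $s'=-s$ and $\epsilon s=a$. The last equation says that all the letters from $R_2$ have sign $\epsilon$.

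The component in $E^r$ is therefore $g_\rho^\epsilon\cdot h\cdot(c'_j\xi^2,0)_j$ for some integers $c'_j$. Its translation vector vanishes, so $\rho$ ends at $e_1$. Its polynomials are then $\epsilon q_{\rho,j}+c_j'\xi^2$. These are constant, so the value of the word is
$$(\epsilon w(\rho),\ y(\rho))\in Z.$$

Let $A_n^+$, $A_n^-$ and $A_n^\pm$ be the sets $R_1R_2^aR_3R_4^b\cap Z$ for the above $a,b$ and for $\Sigma=\{1\}$, $\{-1\}$ and $\{\pm1\}$. Since signs cannot be mixed, $A_n^\pm=A_n^+\cup A_n^-$. Consider the automorphism of $N$ that negates all polynomials, inverts $\x$ and $\y$, and fixes the translations and the last two factors. It fixes $\z$, exchanges the two signs in $R_1$ and $R_2$, and preserves $R_3$ and $R_4$. Hence $A_n^-=\{(-w,y):(w,y)\in A_n^+\}$. Penalties are nonnegative, so
\begin{equation}\label{mirror}
2|A_n^+|-|A_n^\pm|=|A_n^+\cap A_n^-|=\#\{y:(0,y)\in A_n^+\}.
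\end{equation}

We claim that
\begin{equation}\label{member}
(0,y)\in A_n^+\iff(n,y)\in X.
\end{equation}
If $(0,y)\in A_n^+$, then the sequence $\rho$ above is legal, ends at $e_1$, and has output $(n,y)$. So $(n,y)\in X$.

Conversely, let $(n,y)\in X$, and choose an accepting sequence $\rho$ with this output and with length at most $Cn\le Kb\le Ka$. Cut it into $a$ pieces of length at most $K$, and use the sign $+1$ throughout. In $R_3$ take $\epsilon'=-1$ and $\delta=a-b$. Since $\rho$ is legal, \eqref{penalty} gives $q_{\rho,j}=d_j\xi^2$ with $0\le d_j\le Kb$. We can therefore choose $b$ letters from $R_4$ that cancel these polynomials. Since $a\le2b$, their exponents of $\y$ can be chosen to sum to $-a$. The resulting word has value $(0,y)$, which proves \eqref{member}.

Apply Lemma~\ref{kernel} to $N\to N/Z\le H^{r+3}$. For $n\ge5$ only one pair $(a,b)$ contributes to the sum, so $|A_n^+|$ and $|A_n^\pm|$ agree with $m'$-combinations, where $m'$ depends only on $r$ and $k$. Now use \eqref{mirror} and \eqref{member}.
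\end{proof}

\section{Universality of growth functions}\label{universal}

We begin with the restriction that all growth functions obey. Let $G$ be a finitely generated group of polynomial growth. Take a faithful unitriangular integer representation of a subgroup of finite index, and induce it to $G$. The result is faithful. Each of its matrices has one nonzero block in each block row and block column, and these blocks are unitriangular. Thus the entries of a product of $n$ generators are polynomially bounded in $n$. From now on, elements of $G$ are given as matrices in such a representation.

\begin{lemma}[Counting a ball in small space]\label{upper}
Every growth function $\beta_S$ of $G$ is computable in nondeterministic linear space, and is a count of exponent $\alpha$ for every $\alpha>1$.
\end{lemma}

\begin{proof}
To verify that a matrix lies in $S^n$, guess $n$ letters one at a time, storing only their running product and a counter. This takes space $O(\log n)$ and time $n(\log n)^{O(1)}$. Writing the entries as signs and digits in base $n+1$ codes the elements of $S^n$ injectively by tuples in $[0,n]^k$, for a fixed $k$. This proves the second assertion.

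By the Immerman--Szelepcs\'enyi theorem, nonmembership in $S^n$ can also be verified in space $O(\log n)$. Run through all integer matrices within the polynomial bound on the entries. For each, guess whether it lies in $S^n$ and verify the guess, reusing the same space. Every computation that survives has counted exactly $\beta_S(n)$ members, and some computation survives.
\end{proof}

\begin{Thm}[Universality Theorem]\label{univ}
There is an absolute constant $m$ such that the following are equivalent for every function $F:\{2,3,\dots\}\to\Z$.
\begin{enumerate}
\item[(a)] $F$ is polynomially bounded and computable in nondeterministic linear space.
\item[(b)] There are $\kappa\ge1$ and generating sets $S,T$ of $\Gamma_m$ such that $2F(n)=\beta_S(n^\kappa)-\beta_T(n^\kappa)$ for all $n\ge2$.
\item[(c)] There are $\kappa\ge1$ and a generating set $S'$ of $\Gamma_m$ such that, for all $n\ge2$, the residue of $\beta_{S'}(n^\kappa)$ modulo $4n^\kappa+1$ of least absolute value is $2F(n)$.
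\item[(d)] $F$ is a finite rational linear combination of functions $\beta(n^\kappa)$, where each $\kappa$ is a positive integer and each $\beta$ is a growth function of a group of polynomial growth.
\end{enumerate}
In {\rm(b)} the two word metrics can be taken to differ by at most $1$.
\end{Thm}

\begin{proof}
Clearly (b) implies (d). The functions in (c) and (d) are obtained from growth functions by arithmetic on integers with $O(\log n)$ digits. So each of (c) and (d) implies (a), by Lemma~\ref{upper}.

Assume (a). Choose $\kappa\ge3$ so large that $|F(n)|\le n^\kappa$ for all $n\ge2$, and that Lemma~\ref{simulate}(2) applies to both $F$ and $-F$. Since $n^\kappa\ge5$, Theorem~\ref{count} gives two combinations whose values at $n^\kappa$ are $\max(F(n),0)$ and $\max(-F(n),0)$. Their difference $f$ satisfies $f(n^\kappa)=F(n)$. Both programs have type $(r_0,1)$, so $f$ is an $m$-combination for an absolute constant $m$.

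Proposition~\ref{balls} now gives (b), together with the bound on the metrics. It also gives $\beta_{S'}(n^\kappa)\equiv2F(n)$ modulo $4n^\kappa+1$. As $|2F(n)|\le2n^\kappa$, this proves (c).
\end{proof}

\begin{Thm}[Realization Theorem]\label{real}
Let $F$ be a difference of two counts of exponent $\alpha<1$. For every sufficiently large $m$, the group $\Gamma_m$ has generating sets $S,T,S'$ such that, for all $n\ge5$,
$$\beta_S(n)-\beta_T(n)=2F(n),\qquad\beta_{S'}(n)\equiv2F(n)\pmod{(4n+1)^m}.$$
The word metrics of $S$ and $T$ differ by at most $1$. Conversely, every growth function of a group of polynomial growth is a count of every exponent greater than $1$.
\end{Thm}

\begin{proof}
By Lemma~\ref{simulate}(1) and Theorem~\ref{count}, the function $F$ agrees for $n\ge5$ with an $m$-combination for every large $m$. Apply Proposition~\ref{balls}. The converse is part of Lemma~\ref{upper}.
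\end{proof}

\begin{example}[Primes and the M\"obius function]
Trial division factors an integer $y\in[1,n]$ in space $O(\log n)$ and time $n^{1/2}(\log n)^{O(1)}$. So Theorem~\ref{real} applies to the prime counting function, which gives the example in the abstract. Applied to the indicator function of the composite numbers, it gives a generating set $S'$ such that, for $n\ge5$,
$$4n+1\ \text{ divides }\ \beta_{S'}(n)\iff n\text{ is prime}.$$
Applied to $\sum_{y\le n}\mu(y)$, it gives generating sets $S,T$ for which the Riemann hypothesis is equivalent to the estimate $\beta_S(n)-\beta_T(n)=O(n^{1/2+\epsilon})$ for all $\epsilon>0$.
\end{example}

\begin{remark}[One group sees all the others]
Take $F$ in Theorem~\ref{univ} to be a growth function of any group of polynomial growth, of any rank and nilpotency class. Its values for $n\ge2$ can then be read exactly from one growth function of the fixed group $\Gamma_m$.
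\end{remark}

\section{Word length in classes two and three}\label{length}

The words used above change letters many times. In class two this can always be avoided. A \emph{block} of a word is a maximal run of one letter.

\begin{lemma}[Few blocks in class two]\label{blocks}
Let $G$ be nilpotent of class at most two, with generating set $S$. Every word of length $n\ge2$ represents the same element as a word of length $n$ with $O(\log n)$ blocks.
\end{lemma}

\begin{proof}
Fix $a\in S$, and delete its occurrences from the word. The original word is recovered by inserting $k_i\ge0$ copies of $a$ into the $i$th gap of the remaining word. Let $p_i\in[0,n]^S$ count the remaining letters that precede this gap. Commutators are central and bilinear, so the element represented depends only on $\sum_ik_i(1,p_i)$. So does the length.

Suppose $s$ gaps are occupied. The subset sums of their vectors $(1,p_i)$ lie in $[0,n^2]^{|S|+1}$. If $2^s>(n^2+1)^{|S|+1}$, two different subsets have the same sum. After removing their intersection they are disjoint, and the first coordinate shows that both are nonempty. Subtract $1$ from $k_i$ on one subset and add $1$ on the other, and repeat until a gap is empty. This preserves the element and the length, and lowers $s$.

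In this way we reduce the number of blocks of $a$ to $O(\log n)$. No empty gap becomes occupied, so no other letter gains a block. Treat the letters of $S$ one after another.
\end{proof}

The \emph{length problem} for $(G,S)$ takes a matrix $g$ and an integer $n$, both in binary, and asks whether $g\in S^n$.

\begin{Thm}[Length Theorem]\label{lengththm}
The length problem is in $\PSPACE$ for every group of polynomial growth, and in $\NP$ for every nilpotent group of class at most two. For some $m$, it is $\PSPACE$-complete for a generating set of $U^m\times\Z$.
\end{Thm}

\begin{proof}
The first assertion follows from the proof of Lemma~\ref{upper} and Savitch's theorem. In class two, guess the letters and lengths of the $O(\log n)$ blocks given by Lemma~\ref{blocks}, and evaluate the word by repeated squaring.

For hardness, choose a $\PSPACE$-complete set $L\subset\{2,3,\dots\}$ that is decidable in deterministic linear space. Such sets exist by padding. By Lemma~\ref{simulate}(2), a program lists $\{(\nu^\kappa,1):\nu\in L\}$ for some $\kappa\ge3$. Take $N$ and $R_1,\dots,R_4$ from the proof of Theorem~\ref{count}, with $\Sigma=\{1\}$. Put $R_5=\{1\}$ and
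$$P=\bigcup_{t=1}^5R_t\times\{\lambda(t)\}\subset N\times H^4\le U^m.$$
Generate $U^m\times\Z$ by $P\times\{1\}$, its inverse, and a generating set of $U^m\times\{0\}$. An element $(g,n)$ has length at most $n$ exactly when $g\in P^n$.

Given $\nu\ge2$, let $n=\nu^\kappa$, and let $\tau=1\,2^a\,3\,4^b\,5$ be the ordered word of length $n$ with $a-b\in\{0,1\}$. Let $g_0\in Z$ be the element with penalty $0$ and output $1$. No other word has the same value under $\lambda$ as $\tau$. Hence $(g_0,\lambda(\tau))\in P^n$ if and only if $g_0\in A_n^+$. By \eqref{member}, this holds if and only if $\nu\in L$. The element $(g_0,\lambda(\tau),n)$ is a product of boundedly many powers of fixed elements, so its matrix can be computed in time polynomial in $\log\nu$.
\end{proof}

\begin{remark}[The class cannot be lowered]
In class two, $\beta_S(n)$ counts the strings of length $O(\log n)$ that satisfy an $\NP$ predicate. It therefore lies in $\#{\sf P}^{\NP}$. If the indicator function of the set $L$ above satisfied Theorem~\ref{univ}(b) or (c) in a nilpotent group of class two, it would follow that $\PSPACE={\sf P}^{\#{\sf P}^{\NP}}$. So class three is the least possible in the Universality Theorem, unless $\PSPACE$ is contained in the counting hierarchy.
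\end{remark}

\end{document}
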